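\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}{Problem}

\title[Furstenberg and tangency estimates for curves]{Sharp Furstenberg and tangency estimates for plane curves of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Furstenberg set estimate for $n$-parameter families of plane curves, such as circles or graphs of polynomials, assuming that either the family or the chosen subsets of the curves are regular. The exponent is sharp for polynomial graphs, for every $n$ and all values of the two dimensions involved. For circles it is $s+\min\{t,\frac{s+t}2,s+\frac t3,1\}$. As a corollary we obtain exceptional set estimates for restricted projections of every rank in $\R^n$. With no regularity hypothesis, the same method gives the sharp exponent for broad tangency rectangles of maximal order, and a sharp Szemer\'edi--Trotter theorem for polynomially separated curves of any order.
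\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Circles and the Furstenberg set problem}
Circles in the plane are parametrized by points of $\R^3$, and the circles that run along a thin curved rectangle fill a plank tangent to the light cone. Wolff \cite{Wolff} used this dictionary to study waves. Ortiz \cite{Ortiz} used it to reduce a weighted Fourier extension estimate for the cone to a count of planks, and carried out the count with a theorem of Pramanik--Yang--Zahl \cite{PYZ} on $1$-dimensional families of circles. Here we take up the counting problem itself, for families of any dimension and curves with any number of parameters. Its basic form is the following.

\begin{prob}[Circular Furstenberg problem]\label{prob:F}
Suppose $F\subset\R^2$ meets every circle of a $t$-dimensional family in a set of dimension at least $s$. How small can the dimension of $F$ be?
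\end{prob}

For lines in place of circles, the answer is $s+\min\{t,\frac{s+t}2,1\}$. Orponen and Shmerkin \cite{OS} proved this for families with equal Hausdorff and packing dimension, and Ren and Wang \cite{RW} proved it in general. See \cite{OPY} for nonlinear two-parameter families. For circles and $t\le s$ the answer is $s+t$, by F\"assler--Liu--Orponen \cite{FLO}, and Zahl \cite{Zahl} extended this to more parameters. For $t>s$ there are partial results, see \cite{GHORT}.

We work with the following higher-order form of Sogge's cinematic curvature condition, as in \cite{PYZ,Zahl}. Fix $n\ge2$, and let $\|f\|=\max_{j\le n}\|f^{(j)}\|_{L^\infty[0,1]}$.

\begin{defn}
A family $\F\subset C^n([0,1])$ is \emph{$n$-cinematic} with constant $K$ if
\[
\|f\|\le K,\qquad \|f-g\|\le K\max_{0\le j<n}|f^{(j)}(x)-g^{(j)}(x)|
\]
for all $f,g\in\F$ and $x\in[0,1]$.
\end{defn}

Bounded sets of polynomials of degree less than $n$ are $n$-cinematic. Short arcs of nearby circles are $3$-cinematic, since a circle depends smoothly on its $2$-jet at a point. Our exponents come from dividing $t$ among the $n$ derivatives, in steps of height $s$.

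\begin{defn}
For $0<s\le1$ and $0\le t\le n$, the \emph{staircase} of $(t,s)$ is the unique vector of the form
\[
\kappa_j=\min\{1,\max\{0,\lambda-js\}\},\qquad 0\le j<n,
\]
with $\lambda\in\R$ and $\sum_j\kappa_j=t$. For $1\le m\le n$ we put $\Phi_m(t,s)=\kappa_0+\dots+\kappa_{m-1}$.
\end{defn}

Solving for $\lambda$ gives
\[
\Phi_1(t,s)=\min\Big\{1,\ \min_{1\le k\le n}\Big(\frac tk+\frac{(k-1)s}2\Big)\Big\}.
\]
Let $|A|_r$ denote the $r$-covering number of $A$. A finite set $A$ is a \emph{$(\delta,s,C)$-set} if $|A\cap B|\le Cr^s|A|$ for every ball $B$ of radius $r\ge\delta$. It is \emph{regular} if in addition $|A|_r\le Cr^{-s}$ for $\delta\le r\le1$. Given a set $X_f\subset[0,1]$ for each $f\in\F$, let
\[
F_m=\{(x,f(x),f'(x),\dots,f^{(m-1)}(x)):f\in\F,\ x\in X_f\}.
\]
Thus $F_1$ is a Furstenberg set, and $F_2$ also records the tangent directions.

\begin{theorem}\label{thm:main}
Let $0<s\le1$, $0<t\le n$, $K\ge1$ and $\epsilon>0$. There are $\eta,\delta_0>0$ such that the following holds for $\delta<\delta_0$. Let $\F$ be an $n$-cinematic $(\delta,t,\delta^{-\eta})$-set with constant $K$, and let each $X_f$ be a $(\delta,s,\delta^{-\eta})$-set. Suppose that either \textup{(i)} every $X_f$ is regular, or \textup{(ii)} $\F$ is regular. Then
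\[
|F_m|_\delta\ge\delta^{-s-\Phi_m(t,s)+\epsilon},\qquad 1\le m\le n.
\]
\end{theorem}

Theorem \ref{thm:main} is sharp for polynomials, for all $n,m,s,t$, even when (i) and (ii) both hold (Proposition \ref{prop:sharp}). We do not know how to dispense with both hypotheses when $n\ge3$.

\begin{cor}\label{cor:dim}
Let $0<s\le 1$ and $t>0$. Let $\F$ be $n$-cinematic with $\dim_H\F\ge t$, and let $\dim_HX_f\ge s$ for every $f$. If $\dim_PX_f\le s$ for every $f$, or if $\dim_P\F\le t$, then $\dim_HF_m\ge s+\Phi_m(t,s)$. Under either hypothesis, the set in Problem \ref{prob:F} satisfies
\[
\dim_HF\ge s+\min\Big\{t,\ \frac{s+t}2,\ s+\frac t3,\ 1\Big\}.
\]
\end{cor}

\subsection{Restricted projections}
Let $\gamma\colon[0,1]\to\R^n$ be a $C^n$ curve with $\gamma,\gamma',\dots,\gamma^{(n-1)}$ everywhere linearly independent. Let $\pi_{x,m}$ be the orthogonal projection onto the span of $\gamma(x),\dots,\gamma^{(m-1)}(x)$. For $\gamma(x)=(\cos x,\sin x,1)$, these are the projections onto light rays and onto tangent planes of the light cone.

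F\"assler and Orponen \cite{FO} conjectured that for $n=3$ almost all of these projections preserve dimension as far as their rank allows. This was proved in \cite{KOV,PYZ,GGM,GGGHMW}, and by Gan--Guo--Wang \cite{GGW} for all $n$. These works also contain estimates for the exceptional set. The estimates known to us for $n\ge3$ reach the exponent $\Phi_m$ only in limited ranges, such as $t\le s$ or $s=1$.

\begin{cor}\label{cor:proj}
Let $0<s\le1$ and $t>0$. Let $A\subset\R^n$ be a Borel set with $\dim_HA\ge t$, and let $E\subset[0,1]$ have $\dim_HE\ge s$. If $\dim_PE\le s$ or $\dim_PA\le t$, then
\[
\sup_{x\in E}\dim_H\pi_{x,m}(A)\ge\Phi_m(t,s).
\]
In particular, if $\dim_HA=\dim_PA=t$, then
\[
\dim_H\{x:\dim_H\pi_{x,m}(A)<\Phi_m(t,s)\}\le s.
\]
\end{cor}

\subsection{Tangencies, incidences, and an overview of the proof}
Our other two theorems need no regularity. For dyadic $\tau$, a \emph{$\tau$-rectangle} is a product $R=I\times J_0\times\dots\times J_{n-2}$ of dyadic intervals with $|I|=\tau$ and $|J_j|=\tau^{n-1-j}$. We say $f$ is \emph{tangent} to $R$ if $f^{(j)}(x_I)\in J_j$ for all $j\le n-2$, where $x_I$ is the left endpoint of $I$. For circles these are essentially the $\delta,\sqrt\delta$-rectangles of \cite{Wolff,Ortiz}.

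\begin{theorem}\label{thm:tan}
For $K\ge1$ and $\beta,\epsilon>0$ there are $\eta,\tau_0>0$ such that the following holds for $\tau<\tau_0$. Let $\F$ be an $n$-cinematic family of $N$ functions with constant $K$. Let $\mathcal R$ be a set of $\tau$-rectangles, each tangent to a $(\tau,\beta,\tau^{-\eta})$-set of at least $\mu$ members of $\F$. Then
\[
|\mathcal R|\le\tau^{-\epsilon}(N/\mu)^{1+\frac2{n(n-1)}}.
\]
\end{theorem}

Under a weaker broadness hypothesis, Wolff \cite{Wolff} obtained the exponent $3/2$ for circles, and Zahl \cite{Zahl} obtained $1+\frac1{n-1}$ in general.

\begin{theorem}\label{thm:ST}
Let $\F$ be an $n$-cinematic family of $N$ functions, let $P\subset\R^2$ be a set of $M$ points, and suppose both are $\delta$-separated. For every $\epsilon>0$, the number $\mathcal I$ of incidences between $P$ and the graphs of $\F$ satisfies
\[
\mathcal I\le C_{n,K,\epsilon}\,\delta^{-\epsilon}\Big(N+\sum_{k=1}^nM^{\frac2{k+1}}N^{1-\frac2{k(k+1)}}\Big).
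\]
\end{theorem}

For integer points and integer polynomials of height at most $H$, the loss is $H^\epsilon$, and each term is attained. Without separation, the bound of Sharir and Zahl \cite{SZ} for algebraic curves has leading term $M^{\frac{2n}{5n-4}}N^{\frac{5n-6}{5n-4}+\epsilon}$. It was recently improved for circles in \cite{Cut}.

All three theorems come from one local statement. We record the entropy $S$ of the $n$ derivatives of $f$, and of the point $x$, each at its own resolution. The partial derivatives $d_0,\dots,d_{n-1},d_*$ of $S$ are local dimensions. On a short interval, $f^{(j)}$ is nearly a line with slope $f^{(j+1)}$, and the planar theorem forces
\begin{equation}\label{eq:stair}
d_{j+1}>0\ \text{ and }\ d_*>0\quad\Longrightarrow\quad d_j\ge\min\{1,d_{j+1}+d_*\}.
\end{equation}
There are two difficulties. First, the planks that matter lie on a two-dimensional edge of the domain of $S$, where no single pair of derivatives can be linearized. We show that $S$ is nevertheless differentiable almost everywhere on this edge. Second, an inequality that holds almost everywhere says nothing about the creases of $S$. We handle these with a minimum principle, proved by induction on the number of derivatives.

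Several ideas are borrowed. Cohen--Pohoata--Zakharov \cite{CPZ} study incidences through a submodular branching function of several scales, and submodularity is central to the multislicing of B\'enard and He \cite{BH}. The preprint \cite{OAI} on local smoothing applies planar incidence estimates locally to an entropy function, and follows the resulting inequalities backwards along paths. The telescoping in Section \ref{sec:regF} is a form of the induction on scales in \cite{OS}. The only deep result we use is the theorem of Ren and Wang.

\subsection{Paper organization}
Section \ref{sec:planks} defines the entropy function and proves \eqref{eq:stair}. Section \ref{sec:proofs} proves the theorems and corollaries and gives the sharp examples. Section \ref{sec:discuss} describes what remains open. The differentiability statement is proved in Appendix \ref{app}.

\section{Planks and their entropy}\label{sec:planks}

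\begin{remark}[Notation]
We write $p=(a,c)=(a_0,\dots,a_{n-1},c)$ for points of $\R^{n+1}$, with standard basis $e_0,\dots,e_{n-1},e_*$. We call $c$ the \emph{level} of $p$, and the numbers $a_j-a_{j+1}$ its \emph{gaps}. The symbols $\le,\vee,\wedge$ act coordinatewise. We put $\one=e_0+\dots+e_{n-1}$ and $\ee=e_0+\dots+e_{m-1}$. Implicit constants may depend on $n$, $K$ and the points $p$ in question.
\end{remark}

\subsection{The profile of a configuration}
Let
\[
\D=\{(a,c)\in[0,\infty)^{n+1}:0\le a_j-a_{j+1}\le c\ \text{ for } 0\le j\le n-2\}.
\]
This cone is closed under $\vee$. For $p\in\D$, a \emph{$p$-cell} is a set
\[
\{(f,x):x\in I,\ f^{(j)}(x_I)\in J_j\text{ for }0\le j<n\},
\]
where $I,J_j$ are dyadic intervals whose lengths are $\delta^c,\delta^{a_j}$ rounded up to powers of $2$. The functions in a cell form a plank in the parameter space. We write $I_c$ for the interval of level $c$ that contains $x$.

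Call $(f,x)$ and $(g,x')$ \emph{$p$-close} if $|x-x'|\lesssim\delta^c$ and $|(f-g)^{(j)}(x)|\lesssim\delta^{a_j}$ for all $j<n$.

\begin{lemma}\label{lem:close}
If $(f,x)$ and $(g,x')$ are $p$-close, then $\|f-g\|\lesssim\delta^{a_{n-1}}$, and $|(f-g)^{(j)}|\lesssim\delta^{a_j}$ within distance $O(\delta^c)$ of $x$. Hence the pairs in a $p$-cell are mutually $p$-close, and a set of mutually $p$-close pairs meets $O(1)$ $p$-cells.
\end{lemma}
\begin{proof}
The first bound is the cinematic condition. The second follows from Taylor's formula, since $a_i+(i-j)c\ge a_j$ for $i\ge j$.
\end{proof}

\begin{prop}[The profile]\label{prop:profile}
For a sequence $\delta\to0$, let $\PP=\PP_\delta$ be a finitely supported probability measure on $\F_\delta\times[0,1]$, where the $\F_\delta$ are $n$-cinematic with a common constant. Along a subsequence there are sets $\Omega=\Omega_\delta$ with $\PP(\Omega)\ge\delta^{o(1)}$ such that, with $H$ denoting Shannon entropy under $\PP(\,\cdot\mid\Omega)$, the limits
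\[
S(p)=\lim\frac{H(p\text{-cell})}{\log(1/\delta)},\qquad \sigma(c)=\lim\frac{H(I_c\mid f)}{\log(1/\delta)}
\]
exist, and the following hold.
\begin{enumerate}
\item[(P0)] For rational $p\in\D$, every $p$-cell $Q$ meeting $\Omega$ has $\PP(Q\cap\Omega)=\delta^{S(p)+o(1)}$.
\item[(P1)] $S$ and $\sigma$ vanish at $0$, are nondecreasing, and are $1$-Lipschitz for the $\ell^1$ norm.
\item[(P2)] If $p,p',p\wedge p'\in\D$, then $S(p)+S(p')\ge S(p\vee p')+S(p\wedge p')$.
\item[(P3)] If $(a,c)\in\D$ and $c'\ge c$, then $S(a,c')-S(a,c)\ge\sigma(c')-\sigma(c)$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $J$ rational points of $\D$. Each gives a partition with $\delta^{-O(1)}$ cells. By pigeonholing, there is a set $\Omega_0$ with $\PP(\Omega_0)\gtrsim_J(\log\frac1\delta)^{-J}$ such that, in each partition, the cells meeting $\Omega_0$ have the same measure up to a factor of $2$. Repeatedly delete from $\Omega_0$ any cell in which the remaining set has density less than $\PP(\Omega_0)/2J$. This removes at most half of $\Omega_0$. Letting $J\to\infty$ slowly and passing to a subsequence gives (P0).

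Let $p\le p'$. By Lemma \ref{lem:close}, a $p'$-cell meets $O(1)$ $p$-cells, and a $p$-cell meets $O(\delta^{-|p'-p|_1})$ $p'$-cells. This gives the existence of $S$ on all of $\D$, and (P1) for $S$. The same reasoning applies to $\sigma$.

Up to $O(1)$ choices, the $p$-cell and the $p'$-cell together determine the $(p\vee p')$-cell, and each alone determines the $(p\wedge p')$-cell. So (P2) is the submodularity of entropy. Finally, the $(a,c')$-cell determines $I_{c'}$ and, up to $O(1)$ choices, the $(a,c)$-cell. The latter is a function of $(f,I_c)$. Hence the two entropies differ by at least $H(I_{c'}\mid f,I_c)-O(1)$, which is (P3).
\end{proof}

We mostly use (P2) in this form: \emph{an increment of $S$ in some coordinates can only decrease when the other coordinates are raised}.

\subsection{Local dimensions on an edge}
A \emph{block} is a set of consecutive indices $B=\{i,\dots,k\}$. A point of $\D$ has \emph{type $B$} if $c>0$, its gaps with indices $i,\dots,k-1$ equal $c$, and all its other gaps are less than $c$.

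Let $i<k$, and freeze the coordinates $a_j$ with $j\notin B$. In the space of the remaining variables, consider the cone and the plane
\[
\K=\{a_j-a_{j+1}\le c\text{ for }i\le j<k\},\qquad \Pi=\{q(z,c):z,c\in\R\},
\]
where $q(z,c)$ has level $c$ and coordinates $a_j=z+(k-j)c$. We call $\Pi$ the \emph{edge}. Let $U\subset\Pi$ be the open set on which all the other inequalities defining $\D$ that involve these variables are strict. Near a point of $U$, the sets $\D$ and $\K$ coincide.

\subsubsection*{Structure of the argument}
Proposition \ref{prop:trace} produces the local dimensions on $U$. Proposition \ref{prop:stair} shows that they satisfy \eqref{eq:stair}. Proposition \ref{prop:ray} integrates \eqref{eq:stair} along a ray on which the last coordinate of the block is constant.

\begin{prop}[Differentiability on the edge]\label{prop:trace}
There are measurable functions $d_\alpha\colon U\to[0,1]$, for $\alpha\in B\cup\{*\}$, with the following properties.
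\begin{enumerate}
\item[(a)] Along some sequence $\lambda\to0$, for almost every $q\in U$,
\[
S(q+\lambda h)=S(q)+\lambda\,d(q)\cdot h+o(\lambda),
\]
uniformly for $h$ in bounded subsets of $\K$.
\item[(b)] If $v\in\Pi$ is a unit vector with $v_j=0$, then $\partial_vd_j$ is a measure. Its total variation in the interior of a compact parallelogram in $U$ is at most $C_n$ times the perimeter.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{app}. By (a), the derivative of $S|_\Pi$ in a direction $v\in\Pi$ is $d\cdot v$ almost everywhere. By (P3), $d_*\ge\sigma'(c)$ almost everywhere.

We now recall the planar theorem. We state it for finitely supported measures. This form follows from the version for sets by point-line duality and dyadic pigeonholing.

\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Let $0<s\le1$, $0<t\le2$, $C\ge1$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for small $\Delta$. Let $\pi$ be a probability measure on $[-C,C]^2$, and for each $\ell=(\ell_0,\ell_1)$ in its support let $\nu_\ell$ be a probability measure on $[0,C]$. Suppose that $\pi(B_r)\le\Delta^{-\eta}r^t$ and $\nu_\ell(B_r)\le\Delta^{-\eta}r^s$ for all balls of radius $r\ge\Delta$. Then
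\[
\big|\{(u,\ell_0+\ell_1u):\ell\in\operatorname{supp}\pi,\ u\in\operatorname{supp}\nu_\ell\}\big|_\Delta\ge\Delta^{-s-\min\{t,\frac{s+t}2,1\}+\epsilon}.
\]
\end{theorem}

\begin{prop}[The staircase inequality]\label{prop:stair}
At almost every point of $U$, \eqref{eq:stair} holds for $i\le j<k$.
\end{prop}
\begin{proof}
Let $q$ be a point where (a) holds and $d_{j+1},d_*>0$. Put $t'=d_j+d_{j+1}$. Fix a small $\eta>0$, and take $\lambda$ from the sequence in (a), small in terms of $q$ and $\eta$. Define
\[
p=q+\lambda\sum_{l=j+2}^ke_l,\qquad p_1=p+\lambda(e_j+e_{j+1}),\qquad p_2=p+\lambda(e_j+e_*).
\]
These points lie in $\D$. Writing $p=(a,c)$, we have $a_j-a_{j+1}=c\ge\lambda$, and $a_{j+1}-a_{j+2}\le c-\lambda$ if $j+2<n$. By (a), for $0\le v\le\lambda$,
\begin{align}
S(p+v(e_j+e_{j+1}))-S(p)&=t'v+O(\eta\lambda),\label{eq:s1}\\
S(p_1+ve_*)-S(p_1)&=d_*v+O(\eta\lambda),\label{eq:s2}\\
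S(p_2)-S(p)&=(d_j+d_*)\lambda+O(\eta\lambda).\label{eq:s3}
\end{align}
By (P1), we may perturb $p$ and $\lambda$ to rational values, keeping all of these properties. Put $\Delta=\delta^\lambda$, and take $\delta$ far along the sequence.

Fix a $p$-cell $Q$ meeting $\Omega$, with interval $I$, and fix a function $f_0$ occurring in it. For $(f,x)\in Q$ set
\[
\ell(f)=\Big(\frac{(f-f_0)^{(j)}(x_I)}{\delta^{a_j}},\frac{(f-f_0)^{(j+1)}(x_I)}{\delta^{a_{j+1}}}\Big),\qquad u=\frac{x-x_I}{\delta^c}.
\]
By Lemma \ref{lem:close}, $\delta^{2c}\sup_I|(f-f_0)^{(j+2)}|\lesssim\delta^{a_j+\lambda}$. Here we use the bound on the next gap if $j+2<n$, and $c\ge\lambda$ if $j+2=n$. Therefore
\begin{equation}\label{eq:lin}
\delta^{-a_j}(f-f_0)^{(j)}(x)=\ell_0(f)+\ell_1(f)u+O(\Delta).
\end{equation}

For each $p_1$-cell $Q_1\subset Q$ meeting $\Omega$, choose one function $f$ occurring in $Q_1$. Give $\ell(f)$ the weight $\PP(Q_1\cap\Omega)/\PP(Q\cap\Omega)$, and attach to it the law of $u$ on $Q_1\cap\Omega$. The pairs of $Q$ for which $\ell(f)$ lies in a ball of radius $\delta^v$ are mutually $(p+v(e_j+e_{j+1}))$-close. The pairs of $Q_1$ for which $u$ lies in an interval of length $\delta^v$ are mutually $(p_1+ve_*)$-close. So (P0), \eqref{eq:s1} and \eqref{eq:s2} give the hypotheses of Theorem \ref{thm:RW}, with exponents $t'$ and $d_*$ and constant $\Delta^{-O(\eta)}$.

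By \eqref{eq:lin}, the point $(u,\ell_0(f)+\ell_1(f)u)$ varies by $O(\Delta)$ on the intersection of $Q$ with a $p_2$-cell. The $p_2$-cells meeting $Q\cap\Omega$ lie in $O(1)$ $p$-cells, so by (P0) and \eqref{eq:s3} there are at most $\Delta^{-d_j-d_*-O(\eta)}$ of them. Applying Theorem \ref{thm:RW} and letting $\eta\to0$, we find
\[
d_j\ge\min\{t',\tfrac12(t'+d_*),1\}.
\]
Since $d_j<t'$, this is \eqref{eq:stair}.
\end{proof}

\begin{prop}[Growth along a ray]\label{prop:ray}
Let $p=(a,c)$ have type $B=\{i,\dots,k\}$ with $i<k$, and put $w=e_*+\sum_{j\in B}(k-j)e_j$. Suppose that $\beta>0$ and $S(p+ve_k)-S(p)\ge\beta v$ for all small $v>0$. If $p-\lambda'w$ has type $B$ for $0\le\lambda'<\lambda$, then
\[
S(p)-S(p-\lambda w)\ge\int_{[c-\lambda,c]\cap\{\sigma'>0\}}\Big(\sigma'+\sum_{j\in B}(k-j)\min\{1,\beta+(k-j)\sigma'\}\Big).
\]
\end{prop}
\begin{proof}
Let $\psi(z)=S(p+(z-a_k)e_k)$. The set of $z$ with $\psi'(z)\ge\beta$ has positive measure in every interval $(a_k,a_k+v)$. Fix $\theta>0$, and take such a $z$ close to $a_k$. For $c-\lambda+\theta\le b\le c-\theta$, the point $q(z,b)$ lies in $U$. It lies below $p+(z-a_k)e_k$ and has the same $k$th coordinate. By (P2), $d_k(z,b)\ge\psi'(z)\ge\beta$ for almost every such $(z,b)$.

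Where $\sigma'(b)>0$, repeated use of \eqref{eq:stair} gives $d_j\ge\min\{1,\beta+(k-j)\sigma'(b)\}$. For almost every $z$, we may integrate
\[
\frac{d}{db}S(q(z,b))=d_*+\sum_{j\in B}(k-j)d_j
\]
over this range of $b$. Now let $z\to a_k$, and then $\theta\to0$.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

Suppose Theorem \ref{thm:main} fails for some $\epsilon$ and $m$. Then there are counterexamples with $\eta\to0$ and $\delta\to0$, all satisfying (i) or all satisfying (ii). Choose $f$ uniformly from $\F$, and then $x$ uniformly from $X_f$. Let $\PP$ be the law of $(f,x)$, and form its profile. We claim that
\begin{equation}\label{eq:data}
S(v\one,0)\ge tv,\qquad \sigma(c)\ge sc\qquad(0\le v,c\le1).
\end{equation}
The first inequality holds because the functions in a $(v\one,0)$-cell lie in a ball of radius $O(\delta^v)$. For the second, let $\rho_f=\PP(\Omega\mid f)$. Given $f$ and $\Omega$, each interval $I_c$ has probability at most $\delta^{sc-o(1)}/\rho_f$. By Jensen's inequality, the mean of $\log(1/\rho_f)$ on $\Omega$ is at most $\log(1/\PP(\Omega))=o(\log\frac1\delta)$.

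Under (i) the second inequality in \eqref{eq:data} is an equality, and under (ii) the first one is. Pairs whose points in $F_m$ lie in a common $\delta$-cube are $(\ee,1)$-close, so $|F_m|_\delta\ge\delta^{-S(\ee,1)+o(1)}$. We will reach a contradiction by proving
\begin{equation}\label{eq:goal}
S(\ee,1)\ge s+\Phi_m(t,s).
\end{equation}

\subsection{Regular subsets of the curves}
Assume (i), so that $\sigma'=s$ on $[0,1]$. Let $\kappa$ be the staircase of $(t,s)$. For $0<\theta<1$ put
\[
\tilde\kappa_j=(1-\theta)\kappa_j+\theta t/n,\qquad G(a,c)=S(a,c)-\tilde\kappa\cdot a-(1-\theta)sc.
\]
Then $0<\tilde\kappa_j\le1$, $\tilde\kappa_j\le\tilde\kappa_{j+1}+s$, and $\sum_j\tilde\kappa_j=t$.

\begin{lemma}[Minimum principle]\label{lem:min}
Let $p=(a,c)$ have type $B=\{i,\dots,k\}$, with $c\le1$. Then arbitrarily close to $p$ there is a point $p'=(a',c')$ of type $B$, with $a'_j=a_j$ for $j\notin B$, such that
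\[
c'<c,\qquad a_i'\le a_i,\qquad a_k'\ge a_k,\qquad G(p')<G(p).
\]
\end{lemma}
\begin{proof}
We induct on $k-i$. If $i=k$, lower the level slightly and use (P3).

Let $i<k$, and let $c_1$ be slightly less than $c$. Let $\mathcal C$ be the set of points $(a',c')$ with $a'_j=a_j$ for $j\notin B$ that satisfy
\begin{gather*}
c_1\le a'_{k-1}-a'_k\le c'\le c,\qquad a'_i\le a_i,\qquad a_k'\ge a_k,\\
a'_j-a'_{j+1}=c'\quad\text{for } i\le j\le k-2.
\end{gather*}
This set is compact, contains $p$, and lies within $O(c-c_1)$ of $p$. Its points have nonnegative gaps, and their gaps outside the block are less than $c_1$. So $\mathcal C\subset\D$. Let $p'=(a',c')$ minimize $G$ on $\mathcal C$, and suppose that $c'>c_1$.

If $a'_{k-1}-a'_k<c'$, then $p'$ has type $B\setminus\{k\}$. The induction hypothesis gives a nearby point where $G$ is smaller. There $a'_i$ has not increased, $a'_{k-1}$ has not decreased, and $a'_k$ is unchanged. So this point lies in $\mathcal C$, a contradiction.

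If $a'_{k-1}-a'_k=c'$, then $p'$ has type $B$, and $p'+ve_k\in\mathcal C$ for small $v>0$. By minimality, Proposition \ref{prop:ray} applies with $\beta=\tilde\kappa_k$. Since $\min\{1,\tilde\kappa_k+(k-j)s\}\ge\tilde\kappa_j$, it gives
\[
G(p')-G(p'-\lambda w)\ge\theta s\lambda
\]
for small $\lambda>0$. But $p'-\lambda w\in\mathcal C$, again a contradiction.

Thus every minimizer has $c'=c_1$, and therefore has type $B$. In particular $p$ is not a minimizer, so $G(p')<G(p)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} under \textup{(i)}]
Let $\mathcal E\subset\D$ be the compact set of points $(a,c)$ with $0\le c\le1$ and
\[
a_j=\min\{1,\max\{0,y-jc\}\}
\]
for some $y\in\R$. Let $p$ minimize $G$ on $\mathcal E$, and suppose its level $c$ is positive. Since $c\le1$, we may choose $y$ so that $B=\{j:0\le y-jc\le1\}$ is nonempty. Then $p$ has type $B$. The point $p'$ from Lemma \ref{lem:min} has type $B$ and its block coordinates lie in $[0,1]$, so $p'\in\mathcal E$. This contradicts minimality.

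The minimum is therefore attained at level $0$, where $G\ge0$ by \eqref{eq:data}. Taking $y=m$ and $c=1$ shows that $(\ee,1)\in\mathcal E$. Hence $G(\ee,1)\ge0$, and we let $\theta\to0$.
\end{proof}

\subsection{Regular families}\label{sec:regF}
From now on the block is $B=\{0,\dots,n-1\}$, so that $U=\{q(z,c):z,c>0\}$.

\begin{proof}[Proof of \eqref{eq:goal} under \textup{(ii)}]
Put $D=\sum_{j<n}d_j=\partial_zS(q(z,c))$. Apply Proposition \ref{prop:trace}(b) to parallelograms whose lower side tends to level $0$. In the coordinates $(a_j,c)$, it shows that $\partial_cd_j$ is locally a finite measure up to $c=0$. So $d_j(\cdot,c)$ converges in $L^1(0,1)$ as $c\to0$ outside a null set. Since $S(z\one,0)=tz$ on $[0,1]$, the weak limit of $D(\cdot,c)$ is $t$. Hence
\begin{equation}\label{eq:Dt}
D(\cdot,c)\to t\quad\text{in }L^1(0,1).
\end{equation}

By \eqref{eq:data}, the levels $b$ with $\sigma'(b)\ge s$ have positive measure in every interval $(0,b_0)$. Take such a level $b$, small and outside the exceptional null sets. We claim that for almost every $z$,
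\begin{equation}\label{eq:maj}
\sum_{j<m}d_j(z,b)\ge\Phi_m(D(z,b),s).
\end{equation}
Let $\kappa$ be the staircase of $(D(z,b),s)$, which has the same sum as $d_0,\dots,d_{n-1}$. If $d_j\le\kappa_j$ for all $j\ge m$, then \eqref{eq:maj} follows. Otherwise $d_j>\kappa_j\ge0$ for some $j\ge m$. Then \eqref{eq:stair} and the bound $\kappa_{l-1}\le\min\{1,\kappa_l+s\}$ give $d_l\ge\kappa_l$ for all $l<j$, and \eqref{eq:maj} follows again.

It remains to pass from level $b$ to level $1$. Write $q(z,b)=(a(z),b)$, and let $\bar a(z)$ be $a(z)$ with its last $n-m$ entries replaced by $0$. Put $Y=1-nb$. For small $\lambda$, the function $\Xi(a)=S(a,1)-S(a,b+\lambda)$ is nonincreasing in $a$, by (P2). So for $0\le z\le Y$,
\begin{align*}
S(\bar a(z+\lambda),1)-S(\bar a(z),1)
&\ge S(a(z)+\lambda\ee,1)-S(a(z),1)\\
&\ge S(a(z)+\lambda\ee,b+\lambda)-S(a(z),b+\lambda)\\
&\qquad+\Xi(a(z+\lambda))-\Xi(a(z)).
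\end{align*}
Integrate in $z$, divide by $\lambda$, and let $\lambda\to0$ as in Proposition \ref{prop:trace}(a). With $\Xi$ now taken at $\lambda=0$, we obtain
\[
S(\bar a(Y),1)-S(\bar a(0),1)\ge\int_0^Y\sum_{j<m}d_j(z,b)\,dz+\Xi(a(Y))-\Xi(a(0)).
\]
By (P3), $\Xi(a(Y))\ge\sigma(1)-\sigma(b)\ge s-b$. By (P1), $\Xi(a(0))\le S(\bar a(0),1)+O(b)$ and $S(\bar a(Y),1)\le S(\ee,1)$. Thus
\[
S(\ee,1)\ge s+\int_0^Y\Phi_m(D(z,b),s)\,dz-O(b).
\]
The function $\Phi_m(\cdot,s)$ is $1$-Lipschitz, so letting $b\to0$ and using \eqref{eq:Dt} gives \eqref{eq:goal}. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{From Theorem \ref{thm:main} to the corollaries}
We use the discrete Frostman lemma \cite{FO}: a bounded subset of Euclidean space with Hausdorff content $\mathcal H^s_\infty\ge\rho$ contains a $(\delta,s,O(1/\rho))$-set with $O(\delta^{-s})$ elements. It applies to $\F$, which is bi-Lipschitz to a subset of $\R^n$ through the jet at $0$. Fix $\epsilon>0$, take $\eta$ from Theorem \ref{thm:main}, and put $\eta'=\eta/3$.

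\begin{proof}[Proof of Corollary \ref{cor:dim}]
A set of packing dimension at most $s$ is a countable union of sets of upper box dimension less than $s+\eta'$. By countable stability, we may pass to subsets so that $\mathcal H_\infty^{t-\eta'}(\F)>0$, and the contents $\mathcal H^{s-\eta'}_\infty(X_f)$ are bounded below. We may also assume that either $|X_f|_r\le Cr^{-s-\eta'}$ for all $f$ and $r\le 1$, or $|\F|_r\le Cr^{-t-\eta'}$ for all $r\le1$. For circles, the same step and a similarity place the arcs in one fixed $3$-cinematic family.

Let $\beta>\dim_HF_m$. Cover $F_m$ by small dyadic cubes, using at most $2^{k\beta}$ of side $2^{-k}$ for each $k$. Pigeonholing twice gives a large $k$ and a subfamily of content $\gtrsim k^{-2}$ with the following property: for each of its members $f$, the part of $X_f$ covered by cubes of side $2^{-k}$ has content $\gtrsim k^{-2}$. The discrete Frostman lemma now gives the hypotheses of Theorem \ref{thm:main} with $\delta=2^{-k}$. So $\beta\ge s+\Phi_m(t,s)-\epsilon$.
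\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proj}]
As before, we may assume that $\mathcal H^{s-\eta'}_\infty(E)>0$, that $A$ is compact and carries a $(t-\eta')$-Frostman probability measure $\mu$, and that $E$ or $A$ obeys the corresponding covering bound. The functions $f_z(x)=z\cdot\gamma(x)$, $z\in A$, form an $n$-cinematic family. The vector $(f_z(x),\dots,f_z^{(m-1)}(x))$ depends only on $\pi_{x,m}(z)$, in a bi-Lipschitz way.

Suppose $\dim_H\pi_{x,m}(A)<\beta$ for all $x\in E$. Pigeonholing gives a large $k$ and a subset of $E$ of content $\gtrsim k^{-2}$ such that, with $\delta=2^{-k}$, each of its points $x$ has a Borel set $A_x\subset A$ with
\[
\mu(A_x)\gtrsim k^{-2},\qquad |\pi_{x,m}(A_x)|_\delta\le\delta^{-\beta}.
\]
Choose in this subset a $(\delta,s-\eta',O(k^2))$-set $X$ with $|X|\lesssim\delta^{-s}$. By Fubini's theorem, the points $z$ for which $X_z=\{x\in X:z\in A_x\}$ has $\gtrsim k^{-2}|X|$ elements form a set of $\mu$-measure $\gtrsim k^{-2}$. Apply the discrete Frostman lemma to this set, and then Theorem \ref{thm:main}. Since $|F_m|_\delta\lesssim\delta^{-s-\beta}$, we get $\beta\ge\Phi_m(t,s)-\epsilon$.

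For the last assertion, apply the first to the sets $\{x:\dim_H\pi_{x,m}(A)\le\Phi_m(t,s)-1/l\}$, $l\ge1$.
\end{proof}

\subsection{Tangency rectangles}
In the next two proofs, $\langle A\rangle$ denotes $\lim\log A/\log(1/\delta)$ along a subsequence.

\begin{proof}[Proof of Theorem \ref{thm:tan}]
Take counterexamples with $\eta\to0$ and $\delta=\tau\to0$. Since $|\mathcal R|\le\tau^{-O(1)}$, the exponent $\langle N/\mu\rangle$ is finite. Choose $R\in\mathcal R$ uniformly, choose $f$ uniformly from the given set of functions tangent to $R$, and let $x=x_I$. Form the profile of $(f,x)$, and put $p=q(0,1)$.

Each rectangle splits into $O(1)$ $p$-cells, so $S(p)=\langle|\mathcal R|\rangle$. For $v\le1$, the functions in a $(p+ve_{n-1})$-cell lie in a ball of radius $O(\tau^v)$. Hence $S(p+ve_{n-1})-S(p)\ge\beta v$. Proposition \ref{prop:ray} with $\lambda=1$ gives
\[
\langle|\mathcal R|\rangle\ge\Big(1+\binom n2\Big)\sigma(1).
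\]
The pair $(f,I)$ determines $R$, so it has probability at most $(\mu|\mathcal R|)^{-1}$. Since $H(f)\le\log N$, we get $\sigma(1)\ge\langle|\mathcal R|\rangle-\langle N/\mu\rangle$. Together these give $\binom n2\langle|\mathcal R|\rangle\le(1+\binom n2)\langle N/\mu\rangle$, a contradiction.
\end{proof}

\subsection{Incidences}
Take counterexamples to Theorem \ref{thm:ST} with $\delta\to0$, discarding any points that lie on no graph. Let $\PP$ be uniform on the pairs $(f,x)$ with $(x,f(x))\in P$. Multiply all functions and ordinates by $\delta^{2n}$, which preserves the cinematic condition, and form the profile. Put $t=\lim H(f)/\log\frac1\delta$. By separation,
\begin{equation}\label{eq:ts}
t\le\langle N\rangle,\qquad t+\sigma(1)=\langle\mathcal I\rangle.
\end{equation}
We work at levels $c\le2$. For $z\le2$, the $q(z,c)$-cell is determined by $I_c$ up to $O(1)$ choices. For $z\ge Z:=2n+1$, it determines $f$ up to $O(1)$ choices. So
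\begin{equation}\label{eq:ends}
S(q(0,c))=S(0,c),\qquad S(q(Z,c))=t+\sigma(c),
\end{equation}
and the $d_j$ vanish unless $2\le z\le Z$. For $a_0\le4n$ define
\[
W(a)=S(a,4n)-S(a_0e_0,4n),\qquad T(a,c)=S(a,c)-W(a).
\]
Pairs with the same point of $P$ are $(a_0e_0,4n)$-close, so $T\le\langle M\rangle$. By (P2), $W$ is nonincreasing in $a_0$. It is nondecreasing in the other $a_j$, with increments at most those of $S$ at any lower level. So for $v\in\Pi$ with $v_0\ge0$, almost everywhere on the edge,
\begin{equation}\label{eq:T}
\partial_vT\ge v_*d_*+v_0d_0+\sum_{j\ge1,\ v_j<0}v_jd_j.
\end{equation}
At level $0$ we have $T\ge0$, since $W(a)\le S(a,4n)-S(0,4n)\le S(a,0)$. Let $\mathcal Z_j$ be the essential support of $d_j$, a closed subset of $\overline U$.

\begin{lemma}\label{lem:trail}
If $j\ge1$ and $q\in\mathcal Z_j$ has level $c\le1$, then $T(q)\ge(j+1)\sigma(c)$.
\end{lemma}
\begin{proof}
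Fix $\theta>0$. Let $q$ minimize $T-(j+1)\sigma(c)+\theta c$ on the compact set $\bigcup_{l\ge j}\mathcal Z_l\cap\{c\le1\}$. It suffices to show that $q$ has level $0$. Suppose not, and let $l$ be the largest index with $q\in\mathcal Z_l$. Then $d_r=0$ near $q$ for every $r>l$.

We claim that near $q$ in $\D$, the function $S$ depends only on $a_0,\dots,a_l,c$. Suppose inductively that it depends only on $a_0,\dots,a_r,c$, where $r>l$. It satisfies (P2) in these variables, as we see by giving the omitted coordinates common, slightly larger values. For any point near $q$ there is a segment of edge points near $q$ with the same $a_r$ and smaller $a_0,\dots,a_{r-1},c$. By (P2), the derivative of $S$ in $a_r$ is at most $d_r=0$. This proves the claim.

Let $v\in\Pi$ have $v_l=0$ and $v_*=1$, so that $v_r=l-r$. By the claim and (P2), $d_l$ is almost everywhere nonincreasing in the direction $v$ near $q$. Fix a small $\lambda>0$. Since $q\in\mathcal Z_l$, any neighborhood of $q$ contains a set of positive measure of points $q'$ such that $d_l>0$ almost everywhere on the segment $[q'-\lambda v,q']$. On almost all of these segments \eqref{eq:stair} gives $d_0\ge\sigma'$, and then \eqref{eq:T} gives $\partial_vT\ge(l+1)\sigma'$. Letting $q'\to q$, we find that $q-\lambda v\in\mathcal Z_l$ and
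\[
T(q)-T(q-\lambda v)\ge(j+1)\big(\sigma(c)-\sigma(c-\lambda)\big).
\]
This contradicts the minimality of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ST}]
If $\sigma(1)=0$, then $\langle\mathcal I\rangle\le\langle N\rangle$ by \eqref{eq:ts}. Otherwise, choose a level $b<1$ outside the exceptional null sets, with $\sigma'(b)>0$ and $\sigma(b)$ close to $\sigma(1)$. Put $m_j=\int_0^Zd_j(z,b)\,dz$. Let $k\ge1$ be least such that $m_j=0$ for all $j\ge k$. By \eqref{eq:stair}, $d_0\ge d_j$ at level $b$, and $m_j>0$ for $1\le j<k$.

For $1\le j<k$, let $z_j$ be the essential infimum of $\{z:d_j(z,b)>0\}$. Then $q(z_j,b)\in\mathcal Z_j$. By \eqref{eq:T} and Lemma \ref{lem:trail},
\[
\langle M\rangle\ge T(q(Z,b))\ge T(q(z_j,b))+\int_{z_j}^Zd_0(z,b)\,dz\ge(j+1)\sigma(b)+m_j.
\]
Starting instead from $z=0$, where $W=0$, gives $\langle M\rangle\ge S(0,b)+m_0$. By \eqref{eq:ends}, $S(0,b)+\sum_jm_j=t+\sigma(b)$. Adding the $k$ inequalities and letting $\sigma(b)\to\sigma(1)$, we find that for some $k\le n$,
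\[
k\langle M\rangle\ge t+\binom{k+1}2\sigma(1)\ge\binom{k+1}2\langle\mathcal I\rangle-\Big(\binom{k+1}2-1\Big)\langle N\rangle,
\]
where the last step uses \eqref{eq:ts}. In both cases we contradict the choice of the counterexamples.
\end{proof}

\subsection{Sharpness}
The examples are variants of Elekes' grids \cite{Elekes}. For lines, regular examples appear in \cite{OR}.

\begin{prop}\label{prop:sharp}
For polynomials of degree less than $n$, the exponents in Theorems \ref{thm:main}, \ref{thm:tan} and \ref{thm:ST} cannot be improved.
\end{prop}
\begin{proof}
Fix an integer $J>n/\eta$, and put $L=\delta^{-1/J}$. For $0\le\alpha\le1$ let
\[
A(\alpha)=\Big\{\sum_{r=0}^{J-1}u_rL^{-r-\alpha}:u_r\in\mathbb Z,\ 0\le u_r<L^\alpha/2\Big\}.
\]
This is a regular $(\delta,\alpha,C_JL)$-set in $[0,1]$, and $A(0)=\{0\}$. Let $\kappa$ be the staircase of $(t,s)$. Let $\F$ consist of the polynomials $\sum_jc_jx^j$ with $c_j\in A(\kappa_j)$, and let $X_f=A(s)$. For small $\delta$, both (i) and (ii) hold.

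Suppose $\kappa_i<1$. For each $j\ge i$, either $c_j=0$ or $\kappa_j+(j-i)s=\kappa_i$. Multiplying out,
\[
f^{(i)}(x)=\sum_{r=0}^{J-1}w_rL^{-r-\kappa_i}+O_J(\delta),\qquad w_r\in\mathbb Z,\quad 0\le w_r\lesssim_JL^{\kappa_i}.
\]
So the values of $f^{(i)}(x)$ are covered by $O_J(\delta^{-\kappa_i})$ intervals of length $\delta$. This is trivially true when $\kappa_i=1$ as well. Hence $|F_m|_\delta\lesssim_J\delta^{-s-\Phi_m(t,s)}$.

For Theorem \ref{thm:tan}, let $\F$ be a fine net in the unit ball of polynomials. There are $\sim\tau^{-1-\binom n2}$ rectangles, each tangent to a $(\tau,1,O(1))$-set of $\mu\sim\tau^{\binom n2}N$ functions.

For Theorem \ref{thm:ST}, take integers $B,L$ and the polynomials $\sum_{j<k}c_jx^j$ with integer coefficients $1\le c_j\le BL^{k-1-j}$. Take the integer points of $[1,L]\times[1,kBL^{k-1}]$, and rescale. Then $N=B^kL^{\binom k2}$, $M=kBL^k$ and $\mathcal I=NL$, which matches the $k$th term of the sum. The term $N$ is attained by curves through one point.
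\end{proof}

\section{The regularity hypothesis and other open questions}\label{sec:discuss}

We have not solved Problem \ref{prob:F} for arbitrary sets, and the obstacle is easy to locate. Inequality \eqref{eq:stair} carries information only at levels where $x$ branches. For a general $(\delta,s)$-set we know only that $\sigma(c)\ge sc$, and $\sigma$ may be constant on long intervals. Hypothesis (i) rules this out, while hypothesis (ii) lets us work at a single very small level. For lines, Ren and Wang passed from the regular case to the general one with a high-low argument. We expect Theorem \ref{thm:main} to hold without regularity for every $n$, but we have not found a substitute for that step.

Proposition \ref{prop:sharp} concerns polynomials at a single scale. We do not claim that the exponents are optimal for circles, or that Corollaries \ref{cor:dim} and \ref{cor:proj} are optimal within their classes of regular sets. The broadness hypothesis in Theorem \ref{thm:tan} forces $\mu$ to be at least a small power of $1/\tau$, so that theorem does not cover rectangles tangent to just two curves. Finally, our proof of Theorem \ref{thm:ST} compares scales in an essential way, and it does not replace the loss $\delta^{-\epsilon}$ by $N^\epsilon$.

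\appendix
\section{Submodular functions near an edge}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Fix a compact parallelogram $\mathcal P\subset U$ with perimeter $\ell$. Let $h$ be a small vector in the interior of $\K$. Let $S^\eta$ be a mollification of $S$ at a scale $\eta$ that is small in terms of $h$. Near $\mathcal P+h$ we have $0\le\partial_\alpha S^\eta\le1$ by (P1), and $\partial_\alpha\partial_\beta S^\eta\le0$ for $\alpha\ne\beta$ by (P2). Consider the symmetric matrix
\[
M_{\alpha\beta}=\int_{\mathcal P}\partial_\alpha\partial_\beta S^\eta(q+h)\,dq.
\]
For $v\in\Pi$, the divergence theorem in $\Pi$ gives $|Mv|\lesssim\ell|v|$.

Take $u=q(1,1)$ and $v=q(1,0)$. The entries of $u$ are positive. The ratios $v_j/u_j=1/(1+k-j)$ and $v_*/u_*=0$ are all distinct. Expanding the square shows that
\[
\sum_{\alpha<\beta}(-M_{\alpha\beta})\,u_\alpha u_\beta\Big(\frac{v_\alpha}{u_\alpha}-\frac{v_\beta}{u_\beta}\Big)^2=v\cdot Mv-\sum_\alpha\frac{v_\alpha^2}{u_\alpha}(Mu)_\alpha.
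\]
Every term on the left is nonnegative, and the right side is $O(\ell)$. Hence
\begin{equation}\label{eq:mixed}
\int_{\mathcal P}|\partial_\alpha\partial_\beta S^\eta(q+h)|\,dq\lesssim\ell\qquad(\alpha\ne\beta),
\end{equation}
uniformly in $h$ and $\eta$.

Fix $\alpha$. Integrate \eqref{eq:mixed} along a segment in the hyperplane $\{h_\alpha=0\}$, and let $\eta\to0$. This hyperplane and $\Pi$ together span the whole space. So by Fubini's theorem,
\[
\|\partial_\alpha S(\cdot+h)-\partial_\alpha S(\cdot+h')\|_{L^1(\mathcal P)}\lesssim\ell|h-h'|
\]
for all small $h,h'\in\operatorname{int}\K$ in the hyperplane, outside a null set. Thus $\partial_\alpha S(\cdot+h)$ has a limit $d_\alpha$ in $L^1_{\rm loc}(U)$ as $h\to0$ in this way. A general $h\in\operatorname{int}\K$ is such a vector plus a multiple of $u\in\Pi$. Since translation is continuous in $L^1$, the same limit holds as $h\to0$ in $\operatorname{int}\K$ outside a null set.

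Integrating along rays, we find that
\[
\lambda^{-1}\big(S(\cdot+\lambda h)-S(\cdot)\big)\to d\cdot h\quad\text{in }L^1_{\rm loc}(U)
\]
for almost every $h\in\K$. Choose a countable dense set of such $h$, and a sequence $\lambda\to0$ along which the convergence holds almost everywhere for each of them. Since $S$ is Lipschitz, this gives (a).

If $v\in\Pi$ and $v_j=0$, then $\partial_v\partial_jS^\eta$ is a combination of the mixed derivatives in \eqref{eq:mixed}. So (b) follows from the lower semicontinuity of total variation.
\end{proof}

\end{document}
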